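\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vor}{Vor}
\let\e\varepsilon

\title{Face-centred cubic minimizers of the Ohta-Kawasaki functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global minimizers of the Ohta-Kawasaki functional are expected to be periodic. In three dimensions and for strongly unequal volume fractions they should be lattices of droplets. We prove this near the order-disorder transition, for the diffuse interface functional with the quartic double well potential and any sufficiently small, fixed, interface width.

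There are three main results: (1) at the transition there is a unique optimal droplet, which is radial and nondegenerate; (2) at low density the face-centred cubic lattice is the exact and unique periodic ground state of point particles in $\R^3$ with Yukawa repulsion, also in the presence of weak many-body forces; (3) for an interval of masses above the transition, the least Ohta-Kawasaki energy per volume over all flat tori is attained by a face-centred cubic lattice of droplets, and by nothing else. The proofs use the local form of the Kepler conjecture established by Hales and Ferguson.
\end{abstract}

\section{Introduction}

We consider the problem
\begin{equation}\label{eq:F}
\min_u\ \cF(u),\qquad \cF(u):=\int_\T\Big(\frac\e2|\nabla u|^2+\frac1\e W(u)\Big)+\frac12\|u-m\|_{H^{-1}(\T)}^2,
\end{equation}
where $\T$ is a flat three-dimensional torus, $W(u)=u^2(1-u)^2$, and $u$ has mean $m$. A coefficient in front of the last term can be removed by a dilation, so $\e$ and $m$ are the only parameters. Let $m_c$ be the mass at which the constant state ceases to be a minimizer. Our main result, Theorem~\ref{thm:main}, is the following. \emph{For every small $\e>0$ and every $m$ in an interval $(m_c,m_1)$ there is a face-centred cubic (fcc) lattice of droplets $U$ such that no function on any torus has lower energy per volume than $U$, and only the congruent copies of $U$ have the same energy per volume.} The interval does not depend on the torus, so the number of droplets is arbitrary.

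The functional was proposed in \cite{OK} to describe diblock copolymer melts. Van Gennip \cite{vG} transferred it to graphs, computed lamellar and droplet patterns with an MBO scheme, and suggested proving that minimizers have such structures, in parallel with the continuum theory. For lattices of droplets in three dimensions the continuum problem itself has been open. We solve it in the range just described and deduce a statement for fine grid graphs (Corollary~\ref{cor:graph}). In the physics literature a narrow close-packed phase next to the disordered one was predicted by Semenov \cite{Sem} and by Matsen and Bates \cite{MB}.

In one dimension periodicity of minimizers goes back to M\"uller \cite{Mul} and Ren and Wei \cite{RW}. In higher dimensions Alberti, Choksi, and Otto \cite{ACO} showed that energy is uniformly distributed, and Reggiani \cite{Reg} recently proved that lamellae minimize the sharp interface functional at equal volume fractions in dimensions two to seven. The droplet regime has been studied through asymptotic expansions of the energy \cite{CP,Mur,GMS}. The work closest to our setting is that of Kn\"upfer, Muratov, and Novaga \cite{KMN}, on the onset of nonconstant minimizers in three dimensions. These expansions do not determine the arrangement of the droplets in space.

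Even for point particles this is an instance of the crystallization problem \cite{BL}. There are solutions for various potentials in dimension two \cite{Th,OAI} and in dimensions eight and twenty-four \cite{CKMRV}. In dimension three Flatley and Theil \cite{FT} obtained fcc crystallization for potentials with an attractive well, helped by a three-body term. To our knowledge no exact result was available there for the Yukawa potential, which is purely repulsive. Theorem~\ref{thm:particles} provides one.

The mechanism is as follows. Near the transition droplets are far apart. The majority phase screens their charge, so they repel each other through a Yukawa potential, and the distance $\ell$ between neighbours is many screening lengths. To leading order they behave like hard spheres, and the theorem of Hales and Ferguson \cite{H05,HF} favours the close packings. These differ in energy only at order $e^{-\sqrt{8/3}\,\ell}$, far below the error in the hard sphere approximation. We therefore apply the packing inequality only near defects, use an exact elastic expansion elsewhere, and join the two estimates with a slowly varying weight. Many-body forces are of order $e^{-\sqrt3\,\ell}$. Since $\sqrt{8/3}<\sqrt3$, they cannot change the outcome.

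Section~\ref{sec:setup} fixes notation and collects the results that we import. Section~\ref{sec:droplet} identifies the single droplet. In Section~\ref{sec:reduction} we reduce \eqref{eq:F} to a particle system, whose ground states are found in Section~\ref{sec:particles}. Section~\ref{sec:main} contains the main theorem and Section~\ref{sec:future} some open problems.

\section{Setup}\label{sec:setup}

\subsection{The functional}

Functions on $\T=\R^3/\Gamma$ are identified with $\Gamma$-periodic functions. The \emph{size} of $\T$ is the length of a shortest nonzero vector in $\Gamma$. Passing to a finite cover makes the size as large as we like and preserves energy per volume. We write $\cA(u)$ for the integral in \eqref{eq:F}, and $D(w):=\frac12\|w\|_{H^{-1}}^2$, with the homogeneous norm. For $w=u-m$,
\[
E_m(w):=\cF(u)-\cF(m)=\int\Big(\frac\e2|\nabla w|^2+\frac1\e G(w)\Big)+D(w),
\]
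where
\begin{equation}\label{eq:G}
G(w):=W(m+w)-W(m)-W'(m)w=W(w)-6m(1-m)w^2+4mw^3 .
\end{equation}
The same formula defines $E_m$ on $\cH:=H^1(\R^3)\cap\dot H^{-1}(\R^3)$. Critical points are smooth and satisfy
\begin{equation}\label{eq:EL}
-\e\Delta w+\e^{-1}G'(w)+\varphi=0,\qquad -\Delta\varphi=w ,
\end{equation}
where on a torus the Lagrange multiplier is absorbed in $\varphi$. With $\lambda:=W'(m)/\e$ the first equation reads $-\e\Delta u+\e^{-1}W'(u)=\lambda-\varphi$. We denote by $\kappa<\kappa_1$ the positive roots of $\e k^4-\e^{-1}W''(m)k^2+1=0$. They exist for small $\e$ and $m$, and $1/\kappa$ is the screening length.

Let $\sigma:=\int_0^1\sqrt{2W}=\sqrt2/6$ and let $P$ denote perimeter. We use two standard facts about the limit $\e\to0$.
\begin{itemize}
\item[(P1)] $\cA$ $\Gamma$-converges to $\sigma P$, and sequences of bounded energy are locally compact. Suppose that uniformly bounded functions $u_\e$ satisfy $\cA(u_\e+\psi)-\cA(u_\e)\geq-C\int|\psi|$ for uniformly bounded $\psi$ supported in unit balls. Then along a subsequence $u_\e\to\chi_\Omega$ locally, the energy measures converge to $\sigma|\nabla\chi_\Omega|$, and $\Omega$ is an almost minimizer of perimeter. In particular it obeys uniform volume density bounds \cite{Mod,Mag}.
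\item[(P2)] If $u_\e$ are uniformly bounded, have locally bounded energy, and $-\e\Delta u_\e+\e^{-1}W'(u_\e)$ is bounded in $C^1$, then off the support of the limiting energy measure $u_\e$ converges locally uniformly to $0$ or $1$, along a subsequence \cite{Ton}.
\end{itemize}

Set $r_*:=(15\sigma/2)^{1/3}$, $B_*:=B(0,r_*)$, and $e_*:=9\sigma/(2r_*)$. The next lemma is due to Chodosh and Gianocca \cite{CG}. Appendix~\ref{app:drop} derives it from published inequalities.

\begin{lemma}\label{lem:drop}
If $\Omega\subset\R^3$ and $0<|\Omega|<\infty$, then $\sigma P(\Omega)+D(\chi_\Omega)\geq e_*|\Omega|$, with equality exactly for the translates of $B_*$.
\end{lemma}

\begin{definition}
The \emph{critical mass} $m_c=m_c(\e)$ is the infimum of all $m\geq0$ for which $E_m$ takes a negative value on some torus.
\end{definition}

The functions $\Delta\zeta$, $\zeta\in C_c^\infty(\R^3)$, are dense in $\cH$, and each of them can be placed on a large torus without changing its energy. Hence $E_m\geq0$ on $\cH$ and on every torus for $0\leq m\leq m_c$. A recovery sequence for $\chi_{B_*}$ and \eqref{eq:G} then show that at $m=m_c$ we have $m=O(\e)$ and $\limsup_{\e\to0}\lambda\leq e_*$.

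\subsection{Close packings}

A set is \emph{$d$-separated} if its points have mutual distances at least $d$, and \emph{saturated} if it is maximal with this property. Let $\Lambda$ be the fcc lattice with minimal distance $1$. Its volume per point is $v_0=1/\sqrt2$. A \emph{close packing} is a congruent copy of any of the usual stackings of triangular layers with minimal distance $1$. We recall some elementary facts; see \cite[Chapter 1]{DSP}.

A close packing tiles space with regular tetrahedra and octahedra, which we call \emph{cells}. Each vertex lies in eight tetrahedra and six octahedra, and each edge in two of either kind. The smallest distances in $\Lambda$ are $1,\sqrt2,\sqrt3$. Wherever the stacking differs from that of $\Lambda$, the distance $\sqrt{8/3}\approx1.633$ occurs as well. A $1$-separated set in which every point has twelve unit neighbours in the fcc or the hexagonal close packed (hcp) arrangement is a close packing.

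Two sets are \emph{$\eta$-close} in a ball if each point of either set in that ball is within $\eta$ of the other set. We write $\Vor(x)$ for the Voronoi cell of $x$. The following form of the theorem of Hales and Ferguson is derived in Appendix~\ref{app:kepler}.

\begin{lemma}\label{lem:kepler}
For every saturated $1$-separated periodic set $Y$ there is a periodic antisymmetric function $a(x,y)$ on $Y\times Y$, bounded by a universal constant and zero for $|x-y|>3$, with these properties.
\begin{enumerate}
\item The \emph{excess} $|\Vor(x)|+\sum_ya(x,y)-v_0$ is nonnegative at every $x\in Y$.
\item For each $\eta>0$ there is a $c_\eta>0$ such that, if $Y$ is not $\eta$-close to a close packing in $B(x,21)$, then some point within $1/c_\eta$ of $x$ has excess at least $c_\eta$.
\item If $Y$ is $s$-close to a close packing in $B(x,6)$, then $|a(x,y)|\leq Cs$ for all $y$.
\end{enumerate}
\end{lemma}

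\section{The droplet at the critical mass}\label{sec:droplet}

In this section $\e$ is small, $0\leq m\leq C\e$, and constants are independent of $\e$ unless indicated.

\subsection{A comparison principle}

The change of unknown in the next lemma is familiar from FitzHugh-Nagumo systems \cite{dFM}.

\begin{lemma}\label{lem:comp}
Let $\rho\geq0$ and let $\psi,\phi$ be periodic classical solutions of
\begin{equation}\label{eq:lin}
-\e\Delta\psi+\e^{-1}a(x)\psi+\phi=\rho,\qquad-\Delta\phi=\psi .
\end{equation}
Assume that $a\geq a_0$ where $\psi\leq0$, and that $\beta>0$ satisfies $\beta(a_0/\e-\e\beta)\geq1$. Then $\phi\geq0$ and $z:=\psi+\beta\phi\geq0$.
\end{lemma}
\begin{proof}
With $b:=a/\e-\e\beta$ the system becomes
\begin{equation}\label{eq:coop}
(-\Delta+\beta)\phi=z,\qquad(-\e\Delta+b)z=\rho+(\beta b-1)\phi .
\end{equation}
The first equation gives $\beta\phi\geq\min z$. At a minimum point of $z$ we thus have $\psi\leq0$ and $\beta b\geq1$. There the second equation gives $bz\geq(b-1/\beta)z$, so $\min z\geq0$.
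\end{proof}

\begin{lemma}\label{lem:bounds}
Periodic solutions of \eqref{eq:EL} satisfy $w+\kappa^2\varphi\geq0$, $0\leq\varphi\leq C/\e$, and $-C\leq w\leq1+C\e$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:comp} with $a=G'(w)/w$, $a_0=W''(m)$, and $\beta=\kappa^2$. At a maximum of $w$ we then get $G'(w)\leq0$, so $w\leq1+C\e$. Let $M=\varphi(x_0)$ be the maximum of $\varphi$. At a minimum of $w$ we have $G'(w)\geq-\e M$, so $|w|\leq C(1+\e M)^{1/3}$. Harnack's inequality for $M-\varphi$ yields
\begin{equation}\label{eq:harnack}
\varphi\geq M-C(1+\e M)^{1/3}\quad\text{in }B(x_0,1).
\end{equation}
Since $w(x_0)\geq0$, the function $w-2|x-x_0|^2$ has a nonnegative interior maximum in this ball. At that point $0\leq w\leq2$ and $\Delta w\leq12$, so $\varphi\leq C/\e$. By \eqref{eq:harnack}, $M\leq C/\e$.
\end{proof}

\subsection{Limit states}

\begin{definition}
Fix $\e$. Let $m_k\geq m_c$ tend to $m_c$ and let $w_k$ minimize $E_{m_k}$ on tori whose sizes tend to infinity. A locally uniform limit $(w,\varphi)$ of such a sequence $(w_k,\varphi_k)$ is called a \emph{limit state}.
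\end{definition}

By Lemma~\ref{lem:bounds} every such sequence has a subsequence converging in $C^2_{\rm loc}$. The set of limit states is closed under translations and local limits. Testing minimality with $\Delta\zeta$ and using density, we find for every limit state and all $\psi\in\cH$
\begin{equation}\label{eq:locmin}
\cQ_w(\psi):=\int\Big(\frac\e2|\nabla\psi|^2+\frac{W(u+\psi)-W(u)-W'(u)\psi}\e\Big)+D(\psi)\geq0 .
\end{equation}
For compactly supported $\psi$ the left hand side equals $\cA(u+\psi)-\cA(u)+\int(\varphi-\lambda)\psi+D(\psi)$. For bounded $\psi$ supported in a unit ball, $D(\psi)\leq C\int|\psi|$.

\begin{lemma}\label{lem:balls}
Consider limit states along a sequence $\e\to0$, with $\liminf w(0)>0$. Then $\lambda\to e_*$, and a subsequence converges to the characteristic function of a ball of radius $r_*$, locally uniformly off its boundary.
\end{lemma}
\begin{proof}
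We first show that $M:=\sup\varphi$ stays bounded. For this we may assume that $M=\varphi(x_0)$ is attained, so that $\varphi\geq M-C$ in $B:=B(x_0,1)$, as in \eqref{eq:harnack}. Let $q$ minimize $\cA(q)+\int q$ in $B$ with boundary value $\max(1,\sup u)$. Minimality of $u$ and of $q$ gives
\[
0=\cA(u\wedge q)-\cA(u)+\cA(u\vee q)-\cA(q)\geq(M-C)\int_B(u-q)_+ .
\]
If $M$ is large, then $u\leq q$. The limit of the zero phase of $q$ minimizes $\sigma P(F)-|F|$ over $F\subset B$. Since $3\sigma<1$, the isoperimetric inequality gives $F=B$, and by (P2) $q\to0$ uniformly in $B(x_0,\frac12)$. In that ball we therefore have $-\e^2\Delta w+aw\leq-\e$ with $1\leq a\leq C$. An exponential barrier gives $w(x_0)<0$, which contradicts $\Delta\varphi(x_0)\leq0$.

So $\varphi$ is bounded, hence bounded in $C^{1,1/2}$, and $w\geq-\kappa^2\varphi\geq-C\e$. Now (P1) and (P2) apply. Along a subsequence $u\to\chi_\Omega$ with $\Omega\neq\emptyset$, $\lambda\to\lambda_0\leq e_*$, and $\varphi\to\varphi_0$. The limit $\varphi_0$ is bounded, nonnegative, and solves $-\Delta\varphi_0=\chi_\Omega$. It is therefore the Newtonian potential of $\Omega$ plus a nonnegative constant. In particular $\int_\Omega(1+|x|)^{-1}<\infty$. By the density bounds there are arbitrarily large spheres centred at $0$ which miss $\overline\Omega$.

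Let $\Omega_1\neq\emptyset$ be the part of $\Omega$ inside such a sphere and let $\varphi_2\geq0$ be $\varphi_0$ minus the potential of $\Omega_1$. Use \eqref{eq:locmin} to remove $u$ inside the sphere with a cutoff. In the limit,
\[
\sigma P(\Omega_1)+D(\chi_{\Omega_1})-\lambda_0|\Omega_1|+\int_{\Omega_1}\varphi_2\leq0 .
\]
By Lemma~\ref{lem:drop}, $\lambda_0=e_*$, $\Omega_1$ is a ball of radius $r_*$, and $\varphi_2=0$ on $\Omega_1$. Hence $\Omega=\Omega_1$.
\end{proof}

The next lemma shows that droplets repel each other at all distances, so that a limit state contains at most one.

\begin{lemma}\label{lem:single}
For small $\e$ nonzero limit states exist. Each of them lies in $\cH$ and has $E_{m_c}(w)=0$. As $\e\to0$ they converge, after translation, to $\chi_{B_*}$, uniformly outside each neighbourhood of $\partial B_*$.
\end{lemma}
\begin{proof}
Write $G=G_0-J$, where $G_0''=\max(G'',1)$ and $G_0(0)=G_0'(0)=0$. Then $J$ is convex and nonnegative. The function $\rho:=J'(w)/\e\geq0$ is positive exactly where $u>u_0$, with $u_0\approx0.09$ the smaller root of $W''=1$. The pair $(w,\varphi)$ solves \eqref{eq:lin} with $1\leq a=G_0'(w)/w\leq C$. Test the first equation with $w\omega$ and with $\varphi\omega$, where $\omega=\exp(-\theta\sqrt{1+|x-x_0|^2})$. This gives
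\begin{align*}
\int(|\nabla w|^2+w^2+|\nabla\varphi|^2)\,\omega&\leq C_\e\int(\rho^2+\theta w^2+\theta\varphi^2)\,\omega,\\
\int\varphi^2\omega&\leq C_\e\int(|\nabla w|^2+w^2+|\nabla\varphi|^2+\rho^2)\,\omega .
\end{align*}
For small $\theta=\theta(\e)$ it follows that
\begin{equation}\label{eq:decay}
\int(w^2+\varphi^2)\,\omega\leq C_\e\int\rho^2\omega .
\end{equation}
Thus every nonzero bounded solution has $u>u_0$ somewhere. By the definition of $m_c$, nonzero limit states exist.

Let $w=\lim w_k$ be one. By Lemma~\ref{lem:balls} we can translate so that $\rho\not\equiv0$ in $B(0,r_*+1)$ and $u\leq u_0/2$ for $r_*+1\leq|x|\leq r_*+2$. For large $k$ split the function $\rho$ of $w_k$ on its torus as $\rho_1+\rho_2$, where $\rho_1$ is the part in this ball. The two supports are at distance at least $1$. We claim that $\rho_2\to0$ locally.

Let $E^0$ be $E:=E_{m_k}$ with $G_0$ in place of $G$. Let $\Psi(s,t)$ be the minimum of the strictly convex functional $E^0(v)-\int(s\rho_1+t\rho_2)v$ over functions of mean zero, and let $w_{s,t}$ be the minimizer. Then $w_{0,0}=0$ and $w_{1,1}=w_k$. The derivatives of $(w_{s,t},\varphi_{s,t})$ in $s$ and $t$ solve \eqref{eq:lin} with $a=G_0''(w_{s,t})\geq1$ and right hand sides $\rho_1$ and $\rho_2$. By Lemma~\ref{lem:comp} with $\beta=2\e$, both $\varphi_{s,t}$ and $w_{s,t}+2\e\varphi_{s,t}$ increase with $s$ and $t$. Lemma~\ref{lem:bounds} then gives $|w_{s,t}|\leq C$ and $a\leq C$ on $[0,1]^2$.

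Put $A_+:=(-\e\Delta+C/\e)^{-1}$ and $A_-:=(-\e\Delta+1/\e)^{-1}$. For the $t$-derivative $(\psi,\phi)$, \eqref{eq:coop} gives $\phi\geq(1-\Delta)^{-1}A_+\rho_2$, and \eqref{eq:lin} gives $\psi\leq A_-\rho_2-A_+\phi$. On $\R^3$, at distances $r\geq1$, the kernel of $A_+(1-\Delta)^{-1}A_+$ is at least $c\e^2e^{-2r}$ and that of $A_-$ is at most $\e^{-1}e^{-r/\e}$. Therefore
\[
\partial_s\partial_t\Psi=-\int\rho_1\psi\geq I:=\frac{c\e^2}2\int_\T\int_{\R^3}\rho_1(x)\rho_2(y)e^{-2|x-y|}\,dy\,dx,
\]
and so $\Psi(1,1)\geq\Psi(1,0)+\Psi(0,1)+I$.

Let $T_j:=\int_{\{\rho_j>0\}}(\rho_jw_k-J(w_k)/\e)$. Then $E(w_k)=\Psi(1,1)+T_1+T_2$. Since $J$ is convex and nonnegative, $E(w_{1,0})\leq\Psi(1,0)+T_1$ and $E(w_{0,1})\leq\Psi(0,1)+T_2$. Minimality gives $E(w_k)\leq E(w_{0,1})$, hence $I\leq-E(w_{1,0})$. Now $\|w_{1,0}\|_{H^1}\leq C_\e$ because $\Psi(1,0)\leq0$, and $E_{m_c}(w_{1,0})\geq0$. So $I\leq C_\e(m_k-m_c)\to0$, which proves the claim.

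The function $\rho$ of the limit state thus has compact support. By \eqref{eq:decay}, $w$ and $\varphi$ decay exponentially, so $w\in\cH$. Then $0\leq\cQ_w(-w)=-E_{m_c}(w)\leq0$. The last assertion follows from Lemma~\ref{lem:balls}, since $u\leq u_0$ outside $B(0,r_*+1)$.
\end{proof}

\subsection{Uniqueness and nondegeneracy}

We now prove a diffuse analogue of Fuglede's estimate for nearly spherical sets \cite{Fug}. We work along rays, which avoids any regularity theory for the interface.

\begin{lemma}\label{lem:stable}
For small $\e$, $E=E_{m_c}$ has a radial critical point $Q\in\cH$ with the following property. Along a sequence $\e\to0$, let $w\in\cH$ be smooth and uniformly bounded, and let $w\to\chi_{B_*}$ uniformly outside each neighbourhood of $\partial B_*$. Then eventually
\begin{equation}\label{eq:stable}
E(w)-E(Q)\geq\e^2\inf_{y\in\R^3}\|w-Q(\cdot-y)\|_{L^2}^2 .
\end{equation}
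The functions $Q$ themselves converge to $\chi_{B_*}$ in this sense.
\end{lemma}
\begin{proof}
\emph{Step 1: the radial solution.} Minimize $E$ over radial functions with $\|w-\chi_{B_*}\|_{L^2}\leq\frac12\|\chi_{B_*}\|_{L^2}$. On this set \eqref{eq:G} gives $\cA(w)+D(w)\leq C+2E(w)$. A minimizer $Q$ exists because radial $H^1$ embeds compactly in $L^3$. Since $\lambda\to e_*$, a recovery sequence gives $\limsup E(Q)\leq0$. An excursion to $|Q|=\frac14$ at radius $r$ costs energy $cr^2$, so $|Q|\leq\frac14$ outside a fixed ball, and $\int Q^2=O(\e)$ there. By (P1) and Lemma~\ref{lem:drop}, $Q\to\chi_{B_*}$ in $L^2$ and $\cA(Q)\to\sigma P(B_*)$. The constraint is thus inactive and $Q$ solves \eqref{eq:EL}.

Its potential $\bar\varphi$ is bounded in $L^6$ and $\Delta\bar\varphi$ is bounded in $L^4$. So $\bar\varphi$ is bounded in $C^{1,1/4}$ and converges to the potential of $B_*$ in $C^1_{\rm loc}$. Write $\bar u:=m_c+Q$ and $h:=\lambda-\bar\varphi$. Then $h'(r_*)\to r_*/3$, and $\bar u$ is bounded by the maximum principle. By (P2) and convergence of the energy, $\bar u$ has a single transition. That is, there is $r_\e\to r_*$ with $\bar u(r_\e)=\frac12$ such that $\bar u-q((r-r_\e)/\e)\to0$ uniformly, where $q$ is the decreasing solution of $q''=W'(q)$ from $1$ to $0$ with $q(0)=\frac12$. The maximum principle for the differentiated equation gives $|\bar u'|\leq C\e^{-1}e^{-|r-r_\e|/\e}+C\e$. Locally in $r>0$ we have $\e\bar u'^2\rightharpoonup\sigma\delta_{r_*}$ and $-\bar u'\rightharpoonup\delta_{r_*}$, and $\e\bar u''$ is bounded away from $r_*$.

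\emph{Step 2: decomposition into rays.} Fix a small $\eta>0$, then a much smaller $\delta>0$, and let $I:=[r_*-\delta,r_*+\delta]$. Let $\Phi'=\sigma^{-1}\sqrt{2W}\chi_{[0,1]}$. For $u=m_c+w$ and $\omega\in S^2$ define, with integrals taken along the ray through $\omega$,
\[
f:=\int_I(\Phi(u)-\Phi(\bar u))\,dr,\qquad \alpha:=\e\int_0^\infty|\nabla_\omega u|^2\,dr,\qquad e_\omega:=\int_I\Big(\frac\e2u_r^2+\frac{W(u)}\e\Big)dr .
\]
For $|y|\leq\delta/2$, the vector $\int_{S^2}f\omega$ computed for $w(\cdot-y)$ converges uniformly to $\frac{4\pi}3y+O(|y|^2)$. By Brouwer's theorem we may translate $w$ by $o(1)$ so that $\int f\omega=0$. Note that $f\to0$ uniformly. Since $Q$ is critical,
\begin{equation}\label{eq:rays}
E(w)-E(Q)=\cQ_Q(w-Q)=\int_{S^2}\Big(\frac\alpha2+\cA_\omega(u)\Big)+D(w-Q),
\end{equation}
where
\[
\cA_\omega(u):=\int_0^\infty\Big(\frac\e2(u-\bar u)_r^2+\frac{W(u)-W(\bar u)-W'(\bar u)(u-\bar u)}\e\Big)r^2\,dr .
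\]
Call a ray \emph{good} if $e_\omega\leq\sigma+\eta$, and \emph{bad} otherwise. We will define $b(\omega)\geq0$ such that, uniformly in $\omega$,
\begin{equation}\label{eq:ray}
\cA_\omega(u)\geq cb-\big(\tfrac94\sigma+o(1)\big)f^2 .
\end{equation}

On a bad ray put $b:=e_\omega+\e^{-1}\int_{I^c}(u-\bar u)^2r^2\,dr$. Off $I$ the functions $u$ and $\bar u$ lie in the same well. After integration by parts, the contribution of $I$ to $\cA_\omega$ is at least $(r_*-\delta)^2e_\omega-r_*^2\sigma-C\delta-o(1)\geq ce_\omega$. This gives \eqref{eq:ray}.

On a good ray let $r_\e+t$ be the first radius at which $u=\frac12$; then $t\to0$ uniformly. Let $\bar u_t(r):=\bar u(r-t\chi(r))$, where $\chi\in C_c^\infty(0,\infty)$ is a fixed cutoff equal to $1$ near $I$. Put
\[
v:=u-\bar u_t,\qquad b:=\int_0^\infty(\e v_r^2+\e^{-1}v^2)\,r^2\,dr .
\]
The profile $q$ is the unique optimal transition up to translation. By compactness of nearly optimal transitions, $\|v\|_\infty$ and $|\int_I2W(u)/\e\,dr-\sigma|$ are as small as we wish if $\eta$ and then $\e$ are small. The residual $p_t:=-\e\Delta\bar u_t+\e^{-1}W'(\bar u_t)-h$ is $O(|t|)$ and supported in the support of $\chi$. On $I$ it equals
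\[
2\e\bar u'(r-t)\Big(\frac1{r-t}-\frac1r\Big)+h(r-t)-h(r).
\]
By Step 1,
\[
\frac d{dt}\cA_\omega(\bar u_t)=\int p_t\,\partial_t\bar u_t\,r^2\,dr=-\big(2\sigma+\tfrac13r_*^3+o(1)\big)t=-\big(\tfrac92\sigma+o(1)\big)t .
\]
The form $\int(\xi'^2+W''(q)\xi^2)$ is coercive on $\{\xi\in H^1(\R):\xi(0)=0\}$, because it is nonnegative, has a spectral gap, and its kernel is spanned by $q'$, with $q'(0)\neq0$. Apply this to $rv$, which vanishes at $r_\e+t$. Expanding around $\bar u_t$ we obtain
\[
\cA_\omega(u)\geq\cA_\omega(\bar u_t)-C|t|\sqrt{\e b}+cb .
\]
Finally $f=(1+o(1))t+O(\sqrt{\e b})$, and \eqref{eq:ray} follows.

\emph{Step 3: conclusion.} Let $s^2:=\int_{S^2}(\alpha+b+f^2)$. Then $\e\|w-Q\|_{L^2}^2\leq Cs^2$. Suppose that \eqref{eq:stable} fails along a subsequence. Then $s>0$ and $E(w)-E(Q)\leq o(s^2)$. By \eqref{eq:rays} and \eqref{eq:ray}, $s^2\leq C\int f^2\to0$. The Cauchy-Schwarz inequality gives $|\nabla f|^2\leq\sigma^{-2}\alpha\int_I2W(u)/\e\,dr$. Hence
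\[
\tfrac12\alpha\geq\tfrac9{20}\sigma|\nabla f|^2\ \text{ on good rays},\qquad\int_{\rm bad}|\nabla f|\leq C\int\sqrt{\alpha b}\leq Cs^2 .
\]
So $\nabla f/s$ is the sum of a bounded sequence in $L^2$ and a null sequence in $L^1$, and is equi-integrable. The embedding $W^{1,1}(S^2)\subset L^2$, applied to $(|f|/s-K)_+$ with $K$ large, shows that $f/s$ is precompact in $L^2$. Let $F$ be a limit and $\bar F$ its mean. Then $F\in H^1(S^2)$, $F\neq0$, and $\int F\omega=0$.

Bad rays have total measure $O(s^2)$. For radial $\zeta\in C_c^\infty$ we therefore have $\int(w-Q)\zeta=\zeta(r_*)r_*^2\int f+o(s)$. Since $D(\psi)=\sup_\zeta\int(\psi\zeta-\frac12|\nabla\zeta|^2)$, it follows that $\liminf s^{-2}D(w-Q)\geq\frac12r_*^3\int\bar F^2$. Dividing \eqref{eq:rays} by $\sigma s^2$ we arrive at
\[
0\geq\int_{S^2}\Big(\frac9{20}|\nabla F|^2-\frac94F^2+\frac{15}4\bar F^2\Big).
\]
But $\int|\nabla F|^2\geq6\int(F-\bar F)^2$, so the right hand side is positive. This is a contradiction.
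\end{proof}

\begin{theorem}\label{thm:droplet}
For small $\e$ the limit states are $0$ and the translates of $Q$. Moreover $E_{m_c}(Q)=0$, $\partial_mE_m(Q)<0$ at $m=m_c$, and the kernel of $E_{m_c}''(Q)$ in $\cH$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$.
\end{theorem}
\begin{proof}
The first two claims follow from Lemmas~\ref{lem:single} and~\ref{lem:stable} and $E_{m_c}(Q)\geq0$. By \eqref{eq:G} and Lemma~\ref{lem:bounds}, $\e\,\partial_mE_m(Q)=\int(12m-6+4Q)Q^2<0$. An element $\psi$ of the kernel is smooth and bounded, and $E_{m_c}(Q+t\psi)=O(t^3)$. If $\psi$ were not a combination of the $\partial_jQ$, this would contradict \eqref{eq:stable} for $t$ small enough depending on $\e$.
\end{proof}

\section{Reduction to a particle system}\label{sec:reduction}

From now on $\e$ is fixed, constants may depend on it, and $m$ is close to $m_c$. Let $L:=-\e\Delta+\e^{-1}W''(m)+(-\Delta)^{-1}$. Then $E_m(w)=\frac12\langle w,Lw\rangle-\int\cN(w)$, where $\cN$ is a combination of $w^3$ and $w^4$. With $n:=\cN'$ and $Y_k(x):=e^{-k|x|}/(4\pi|x|)$, equation \eqref{eq:EL} becomes
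\begin{equation}\label{eq:K}
w=K*n(w),\qquad K=\frac{\kappa_1^2Y_{\kappa_1}-\kappa^2Y_\kappa}{\e(\kappa_1^2-\kappa^2)},\qquad\varphi=\frac{Y_\kappa-Y_{\kappa_1}}{\e(\kappa_1^2-\kappa^2)}*n(w).
\end{equation}
Note that $\int K=0$.

\begin{lemma}\label{lem:tail}
$Q$ extends to a smooth branch $Q_m$ of radial solutions, with $E_m(Q_m)=-(c_1+o(1))(m-m_c)$ for some $c_1>0$. Uniformly in $m$ we have $|\nabla^jQ_m(x)|\leq C_je^{-\kappa|x|}$ and, for $|y|\geq1$,
\begin{equation}\label{eq:pair}
-\int n(Q_m(x))\,Q_m(x-y)\,dx=A_mY_\kappa(y)+O(e^{-1.9\kappa|y|}).
\end{equation}
Here $A_m$ is positive and continuous in $m$, and derivatives of the error obey the same bound.
\end{lemma}
\begin{proof}
The branch and its energy come from Theorem~\ref{thm:droplet} and the implicit function theorem among radial functions. Since $n(w)=O(w^2)$ and $Q_m\to0$ uniformly at infinity, \eqref{eq:K} gives decay at every rate below $\kappa$ by comparison. Inserting this in \eqref{eq:K} gives the rate $\kappa$.

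The left hand side of \eqref{eq:pair} is $-K*n(Q_m)*n(Q_m)$, and $n(Q_m)$ decays at rate $2\kappa<\kappa_1$. The mean value property of $Y_\kappa$ gives \eqref{eq:pair} with
\[
A_m=\frac{\kappa^2q_m^2}{\e(\kappa_1^2-\kappa^2)},\qquad q_m:=\int n(Q_m)\frac{\sinh\kappa|x|}{\kappa|x|}\,dx .
\]
If $q_{m_c}$ were zero, \eqref{eq:K} would give $\bar\varphi=o(Y_\kappa)$ at infinity. But $\bar\varphi=Y_\kappa*(Q+\kappa^2\bar\varphi)$, and the second factor is nonzero and nonnegative by Lemma~\ref{lem:bounds}. Hence $q_{m_c}\neq0$.
\end{proof}

We now measure lengths in units of $1/\kappa$, and choose the unit of energy such that the main term in \eqref{eq:pair} is
\[
V(r):=e^{-r}/r .
\]
Let $\mu:=-E_m(Q_m)$ in these units. It is comparable to $m-m_c$.

\begin{definition}\label{def:R}
A \emph{weak many-body term} with constants $C_1,\theta>0$ is a function $R(x,X)$, defined for sufficiently separated $X\subset\R^3$ and $x\in X$, with the following properties. It is invariant under isometries and $R(x,\{x\})=0$. If $X$ is $d$-separated and $x\in X'\subset X$, then $R(x,X)-R(x,X')$ and its partial derivatives of order at most two in the positions of the points are bounded by
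\begin{equation}\label{eq:R}
C_1\exp\big(-1.7d-\theta\dist(x,X\setminus X')\big).
\end{equation}
For a periodic set $X$ with $N$ points in $\T$ we put
\begin{equation}\label{eq:H}
H(X):=\sum_{x\in X/\Gamma}\Big(\frac12\sum_{y\in X\setminus\{x\}}V(|x-y|)+R(x,X)\Big)-\mu N .
\end{equation}
\end{definition}

The next lemma is a Lyapunov-Schmidt reduction which is uniform in the number of droplets, as in work on many-spike solutions \cite{LNW}. What matters here is the exponent $1.7$ in \eqref{eq:R}.

\begin{lemma}\label{lem:reduction}
There are $d_0,C_1,\theta$ such that, for $m$ near $m_c$, each $d$-separated $X$ with $d\geq d_0$ determines a function
\[
w_X=\sum_{x\in X}Q_m(\cdot-x)+O(e^{-0.99d}).
\]
The map $X\mapsto w_X$ commutes with isometries. For periodic $X$, $w_X$ has mean zero and $E_m(w_X)=H(X)$, for a weak many-body term with constants $C_1,\theta$. Given any $d\geq d_0$, if $m-m_c\geq0$ is small enough and the size of $\T$ is large enough, then every minimizer of $E_m$ on $\T$ is $w_X$ for a periodic $d$-separated $X$.
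\end{lemma}
\begin{proof}
\emph{Step 1: construction.} Write $Q_x:=Q_m(\cdot-x)$, $w_0:=\sum Q_x$, and $n_0:=\sum n(Q_x)$. Let $Z_x$ be the translate to $x$ of $\chi\nabla Q_m$, for a fixed radial cutoff $\chi\geq0$. We seek $w_X=w_0+v$ and $c_x\in\R^3$ with
\begin{equation}\label{eq:LS}
v=K*\Big(n(w_0+v)-n_0+\sum_xc_x\cdot Z_x\Big),\qquad\int vZ_x=0\quad(x\in X).
\end{equation}
The linearization on $C_b(\R^3)\times\ell^\infty$ is
\[
T_X(v,c):=\Big(v-K*\big(n'(w_0)v+\textstyle\sum c_x\cdot Z_x\big),\ \big(\int vZ_x\big)_x\Big).
\]
For a single point $T_X$ is Fredholm of index zero. An element of its kernel has $v\in\cH$. Pairing with $\nabla Q_m$ gives $c=0$, and then Theorem~\ref{thm:droplet} gives $v=0$ at $m=m_c$. So $T_{\{x\}}$ is uniformly invertible for $m$ near $m_c$.

For general $X$ choose a partition $\chi_0^2+\sum\chi_x^2=1$ with gradients $O(1/d)$, where $\chi_x=1$ on $B(x,d/4)$ and $\chi_x=0$ outside $B(x,d/2)$. On sequences let $\chi_x$ select the entry at $x$ and let $\chi_0$ act as zero. The commutators with $K*$ sum to $O(1/d)$. Hence $\chi_0^2+\sum\chi_xT_{\{x\}}^{-1}\chi_x$ is a left and right inverse of $T_X$ up to $O(1/d)$, and $T_X$ is uniformly invertible for large $d$. Conjugation with $e^{\theta_0g}$, for $g$ $1$-Lipschitz, changes $T_X$ by $O(\theta_0)$. So the same holds in the corresponding weighted norms, for a fixed small $\theta_0\in(0,1)$.

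The residual $n(w_0)-n_0$ and its derivatives in the positions are $O(e^{-0.99d})$. The contraction principle gives a solution of \eqref{eq:LS}, unique in a fixed small ball. Differentiating \eqref{eq:LS} shows that $(v,c)$ and its partial derivatives in the positions, up to order three, are $O(e^{-0.99d})$. If $X'\subset X$, subtract the two systems and use the weighted bound with $g$ a truncation of $\dist(\cdot,X\setminus X')$. This gives
\begin{equation}\label{eq:local}
|v_X(y)-v_{X'}(y)|\leq Ce^{-\theta_0\dist(y,X\setminus X')}.
\end{equation}
Equivariance follows from uniqueness, and the mean is zero because $\int K=0$.

\emph{Step 2: the energy.} By \eqref{eq:LS}, $\langle w_X,Lw_X\rangle=\int(n_0w_X+n(w_X)v)$. Therefore
\[
E_m(w_X)=-\mu N-\frac12\sum_{x\in X/\Gamma}\sum_{y\neq x}\int_{\R^3}n(Q_x)Q_y+\int_\T\varrho_X,
\]
where
\[
\varrho_X:=\Big[\sum_x\cN(Q_x)+\sum_{x\neq y}n(Q_x)Q_y-\cN(w_0)\Big]+\Big[\frac{n_0+n(w_X)}2\,v-\cN(w_X)+\cN(w_0)\Big].
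\]
The second bracket is $\frac12(n_0-n(w_0))v$ plus a polynomial divisible by $v^3$. The first contains only monomials $Q_x^2Q_y^2$ and monomials with at least three distinct centres.

The sum $S$ of the distances from any point to three $d$-separated points is at least $\sqrt3\,d$. Indeed, if their triangle has an angle of at least $120^\circ$, then $S\geq2d$. Otherwise the minimum of $S^2$ is half the sum of the squared sides plus $2\sqrt3$ times the area, and the area is at least $\sqrt3d^2/4$. It follows that $\varrho_X$ and its derivatives in the positions, up to order three, are $O(e^{-1.73d})$ pointwise. Also \eqref{eq:local} holds for $\varrho$, including the case $X'=\emptyset$.

Let $\pi_x(y)$ be proportional to $\exp(-\sqrt{1+|y-x|^2})$, normalized by $\sum_{x\in X}\pi_x=1$. Define $R(x,X)$ as $\int_{\R^3}\pi_x\varrho_X$ plus half the sum of the errors in \eqref{eq:pair} over the pairs containing $x$. Then $E_m(w_X)=H(X)$, and the pair errors satisfy \eqref{eq:R}. Let $g(y)$ be the difference between the values of $\pi_x(y)\varrho(y)$ for $X$ and for $X'$. From $\pi_x(y)\leq C\min(1,e^{\dist(y,X)-|y-x|})$ and \eqref{eq:local} we get, for some $\theta_1>0$,
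\[
|g(y)|\leq Ce^{-\theta_1r},\qquad r:=|y-x|+\dist(x,X\setminus X').
\]
Interpolate between this and the bound on third derivatives, on a unit square in the position variables concerned. The derivatives of $g(y)$ of order at most two are then bounded by $C\min(e^{-1.73d},e^{-\theta_1r/3})\leq Ce^{-1.7d-\theta r}$. Integration over $y$ gives \eqref{eq:R}.

\emph{Step 3: minimizers.} Take minimizers $w_k$ as in the definition of limit states. By Theorem~\ref{thm:droplet} every local limit of their translates is $0$ or a translate of $Q$. Hence there are periodic sets $X_k$, with separation tending to infinity, such that $\|w_k-\sum_{x\in X_k}Q_x\|_\infty\to0$. The matrix $\int\chi\nabla Q\otimes\nabla Q$ is invertible. By a contraction in $\ell^\infty$ we can move the points by $o(1)$ so that the orthogonality conditions in \eqref{eq:LS} hold. Then $w_k-w_0$ solves \eqref{eq:LS} with $c=0$, so $w_k=w_{X_k}$.
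\end{proof}

\section{Crystallization of the particle system}\label{sec:particles}

In this section $R$ is any weak many-body term. Constants may depend on $C_1$ and $\theta$, but not on $X$ or $\T$, and $o(1)$ refers to $\mu\downarrow0$. The division into defects and elastic regions follows the strategy of \cite{Th,FT}.

\subsection{Normalization}\label{sec:norm}

Let $e(t)-\mu$ be the value of $H$ per point for $t\Lambda$. By \eqref{eq:R}, applied to successive shells of the lattice, $e(t)\sim6V(t)$ and $e'(t)\sim6V'(t)$ as $t\to\infty$. Removing one point of $X/\Gamma$ from a $d$-separated set changes $\sum R$ by at most $Ce^{-1.7d}$. Fix $d_0$ so large that for $d\geq d_0$ this is at most $V(d)/4$, and $e(d)\geq V(d)$.

Let $\ell$ minimize $(e(t)-\mu)/t^3$ over $t\geq d_0$. The minimum is negative, so $\ell\to\infty$ as $\mu\to0$. From $-\ell e'(\ell)=3(\mu-e(\ell))$ we obtain
\begin{equation}\label{eq:ell}
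\ell=\log(2/\mu)+o(1).
\end{equation}
Define $d_1$ by $V(d_1)=4\mu$, so that $d_1=\ell-O(\log\ell)$. If $X$ has minimal distance $d\in[d_0,d_1)$, then removing a point of a closest pair lowers $H$ by at least $V(d)/4-\mu>0$. It thus suffices to consider $d_1$-separated sets.

We divide lengths by $\ell$ and energies by $e^{-\ell}$, keeping the same symbols. Now
\[
V(r)=\frac{e^{-\ell(r-1)}}{\ell r},
\]
and $X$ is $d_1$-separated with $d_1=1-o(1)$. Let $-p$ be the value of $H$ per volume for $\Lambda$. Then $pv_0\to2$, and our aim is to show $H(X)+p|\T|\geq0$.

Let $V_0$ be $V$ times a fixed cutoff which is $1$ for $r\leq1.68$ and $0$ for $r\geq1.7$. We move $V-V_0$ into $R$. For all $0.99$-separated sets the bound \eqref{eq:R} then becomes
\begin{equation}\label{eq:tau}
\tau e^{-\dist(x,X\setminus X')},\qquad\tau:=e^{-0.67\ell}.
\end{equation}
Let $h_0,h_0'$ be the value and derivative at $t=1$ of $6V(t)+3V(\sqrt2t)+pv_0t^3$. Let $R_0,R_0'$ be those of $R(0,t\Lambda)$. The choice of $\ell$ and $p$ means that
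\begin{equation}\label{eq:balance}
h_0+R_0=\mu,\qquad h_0'+R_0'=0 .
\end{equation}
In particular $h_0'=O(\tau)$. Also $h_0=pv_0+o(1)$.

Pass to a large torus and add points to $X$ to obtain a saturated $d_1$-separated periodic set $\bar X$. Voronoi cells are taken with respect to $\bar X$. Fix a small $\eta>0$, to be chosen below. A point $x\in\bar X$ is \emph{regular} if $B(x,20)$ contains no added point and $\bar X$ is $\eta$-close to a close packing there. A regular point is \emph{cubic} if $\bar X$ is $\eta$-close to a congruent copy of $\Lambda$ in $B(x,10)$. Let $\cB$ be the set of irregular points and $\mathcal S$ the set of regular points which are not cubic. A \emph{bond} $b$ is a pair of points of $X$ at distance $1+\delta_b<1.2$. With all counts and sums taken per period, define the \emph{defect}
\[
\cD:=\#\cB+\#\mathcal S+\sum_b\delta_b^2 .
\]
For regular $x$ let $s(x)$ be the largest $|\delta_b|$ among the bonds in $B(x,10)$. Near such a point, $X$ tiles space by slightly deformed cells. Each cell is infinitesimally rigid and has $3k-6$ edges, where $k$ is its number of vertices. So its shape is a smooth function of its edge lengths. Gluing cells along faces we see that
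\begin{equation}\label{eq:rigid}
X\text{ is $Cs(x)$-close to a close packing in }B(x,7),\text{ and to a copy of $\Lambda$ if $x$ is cubic.}
\end{equation}

\subsection{Short range interactions}

\begin{lemma}\label{lem:short}
There are $\eta,c>0$ such that, for large $\ell$,
\[
\sum_{\{x,y\}\subset X}V_0(|x-y|)+p|\T|\geq Nh_0+\frac{h_0'}6\sum_b\delta_b+ce^{-0.66\ell}\cD .
\]
\end{lemma}
\begin{proof}
In this proof $C$ does not depend on $\eta$ or on the parameter $\beta$ below. For $x\in X$ let
\[
h(x):=p|\Vor(x)|+\frac12\sum_{y\in X,\ 0<|x-y|<1.5}V(|x-y|),
\]
and for added points let $h(x):=p|\Vor(x)|$. Within distance $15$ of each point of $\mathcal S$ there is a pair whose distance lies in $(1.6,1.65)$. Since $V_0\geq0$, the left hand side in the lemma is at least
\begin{equation}\label{eq:stack}
\sum_{x\in\bar X}h(x)+ce^{-0.66\ell}\#\mathcal S .
\end{equation}

\emph{Step 1: the elastic expansion.} Let $g(\delta):=V(1+\delta)-V(1)-V'(1)\delta$. From $V''(r)\geq\ell e^{-\ell(r-1)}/r$ we get $g(\delta)\geq C^{-1}\min(|\delta|,\ell\delta^2)$. For $|\delta|\leq2\eta$ this implies
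\begin{equation}\label{eq:g}
|\delta|\leq Cg(\delta)+1/\ell,\qquad\delta^2\leq C(\eta+1/\ell)g(\delta).
\end{equation}

Let $T$ be a cell with $k\in\{4,6\}$ vertices, all regular. For a vertex $x$ let $h_T(x):=p|\Vor(x)\cap T|$, plus $\frac12V(|x-x'|)$ if $T$ is an octahedron and $x'$ is opposite to $x$. Only the Voronoi cells of its own vertices meet $T$. Thus $\sum_xh_T(x)$ is $p|T|$ plus the energy of the diagonals. This is a smooth function of the edge lengths, with second derivatives bounded uniformly in $\ell$. The symmetries of a regular cell act transitively on its edges, so
\[
\sum_{x\in T}h_T(x)=k\alpha_k+2\gamma_k\sum_{b\subset T}\delta_b+kr_T,\qquad|r_T|\leq C\sum_{b\subset T}\delta_b^2,
\]
with constants $\alpha_k,\gamma_k$. The numbers $t_T(x):=h_T(x)-\alpha_k-\gamma_k\sum_{x\in b\subset T}\delta_b-r_T$ sum to zero and are $O(s(x))$. Define the antisymmetric function $a_1(x,y):=\sum_{T\ni x,y}(t_T(x)-t_T(y))/k$. If $\dist(x,\cB)>2$, summation over the cells at $x$ gives
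\begin{equation}\label{eq:elastic}
h(x)=h_0+\sum_{b\ni x}\Big(\frac12g(\delta_b)+\frac{h_0'}{12}\delta_b\Big)+\sum_ya_1(x,y)+O(s(x)^2).
\end{equation}
Here the coefficient of $\delta_b$ is $\frac12V'(1)+2\gamma_4+2\gamma_6$ for every bond and every stacking. It is identified as $h_0'/12$ by taking $X=t\Lambda$.

\emph{Step 2: the weight.} For small $\beta>0$ let
\[
\vartheta(x):=0\ \text{ if }\dist(x,\cB)\leq30,\qquad\vartheta(x):=\min\big(1,\beta e^{\beta\dist(x,\cB)}\big)\ \text{ otherwise}.
\]
If $\cB$ is empty, $\vartheta\equiv1$. Let $\mathcal Z$ be the set of points within distance $10$ of $\{\vartheta<1\}$. Then $\#\mathcal Z\leq C_\beta\#\cB$. Within distance $50$ of $\cB$ we have $\vartheta\leq C\beta$. If $\dist(x,\cB)>40$ and $|x-y|\leq10$, then $|\vartheta(x)-\vartheta(y)|\leq C\beta\vartheta(x)$. Put $\mathcal E:=\sum_x\vartheta(x)\sum_{b\ni x}g(\delta_b)$. For fixed $\beta$, \eqref{eq:g} gives
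\[
\sum_x\vartheta s^2\leq C(\eta+1/\ell)\mathcal E+C\beta\#\cB,\qquad\sum_{x\in\mathcal Z}\vartheta s\leq C\mathcal E+(C\beta+o(1))\#\cB .
\]

Let $a_2$ be the function given by Lemma~\ref{lem:kepler} for $\bar X/d_1$, scaled back to $\bar X$. Both $a_1$ and $a_2$ are bounded, antisymmetric, and of range at most $3$. At regular points they are bounded by $Cs(x)+o(1)$, by \eqref{eq:rigid}. Hence for $j=1,2$
\begin{equation}\label{eq:transfer}
\Big|\sum_{x,y}\vartheta(x)a_j(x,y)\Big|=\frac12\Big|\sum_{x,y}(\vartheta(x)-\vartheta(y))a_j(x,y)\Big|\leq C\beta\mathcal E+(C\beta+o(1))\#\cB .
\end{equation}
The same holds with $1-\vartheta$ in place of $\vartheta$.

\emph{Step 3: joining the two estimates.} Multiply \eqref{eq:elastic} by $\vartheta$ and sum. In the linear term we may replace $\vartheta$ by $1$ at a cost $O(\tau)\#\mathcal Z$. We fix $\eta$ so small that, for small $\beta$,
\begin{equation}\label{eq:good}
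\sum_{\bar X}\vartheta h\geq h_0\sum_X\vartheta+\frac{h_0'}6\sum_b\delta_b+\frac14\mathcal E-(C\beta+o(1))\#\cB .
\end{equation}
For the remaining part we use $h\geq p|\Vor|$ and Lemma~\ref{lem:kepler}. Each irregular point has, within a distance depending only on $\eta$, either an added point or a point of excess at least $c_{\eta/2}$. At that point $1-\vartheta\geq\frac12$ if $\beta$ is small. An added point contributes the volume $v_0d_1^3$ without belonging to $X$. Since $1-\vartheta$ is supported in $\mathcal Z$ and $pv_0d_1^3=h_0+o(1)$, \eqref{eq:transfer} yields
\begin{equation}\label{eq:bad}
\sum_{\bar X}(1-\vartheta)h\geq h_0\sum_X(1-\vartheta)+(c'-C\beta-o(1))\#\cB-C\beta\mathcal E,
\end{equation}
where $c'>0$ depends only on $\eta$.

Now fix $\beta$ small, take $\ell$ large, and add \eqref{eq:good} and \eqref{eq:bad}. The surplus is at least $c(\#\cB+\mathcal E)$. Since $\sum_b\delta_b^2\leq C\mathcal E+C_\beta\#\cB$, the lemma follows from \eqref{eq:stack}.
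\end{proof}

\subsection{Long range and many-body interactions}

\begin{lemma}\label{lem:long}
For large $\ell$,
\[
\Big|\sum_xR(x,X)-NR_0-\frac{R_0'}6\sum_b\delta_b\Big|\leq C\tau\cD .
\]
\end{lemma}
\begin{proof}
For $n\geq1$ let $s_n(x)^2$ be the sum of $\delta_b^2$ over the bonds in $B(x,200n)$. Call $x$ \emph{$n$-perfect} if all points of $\bar X$ in $B(x,100n)$ are cubic and $s_n(x)\leq\eta_1n^{-2}$, for a small fixed $\eta_1$. Then
\begin{equation}\label{eq:count}
\sum_xs_n(x)^2\leq Cn^3\cD,\qquad\#\{x\text{ not $n$-perfect}\}\leq Cn^7\cD .
\end{equation}

Let $x$ be $n$-perfect. At neighbouring points of $B(x,100n)$ the copies of $\Lambda$ from \eqref{eq:rigid} differ by a rotation and a translation of size $Cs_n$. Chaining along paths of $O(n)$ bonds shows that $X$ is $Cn^2s_n$-close to a single copy of $\Lambda$ in $B(x,50n)$. After an isometry we can thus label the points there as $\iota(z)=z+\xi(z)$, $z\in\Lambda$, with $\iota(0)=x$ and $|\xi|\leq Cn^2s_n\leq C\eta_1$.

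Let $\Lambda_n:=\{z\in\Lambda:|z|\leq n\}$ and $R_n(x):=R(x,\iota\Lambda_n)-R(x,\iota\Lambda_{n-1})$. The labelling is unique up to the point group of $\Lambda$, so $R_n(x)$ is well defined. By \eqref{eq:tau} and \eqref{eq:count},
\begin{equation}\label{eq:telescope}
\sum_xR(x,X)=\sum_{n\geq1}\ \sum_{x\ n\text{-perfect}}R_n(x)+O(\tau\cD).
\end{equation}

Below $\tau_n$ denotes quantities of the form $C\tau n^Ce^{-n}$. Let $R_n^0$ and $R_n'$ be the value and derivative at $t=1$ of $R_n$ for $t\Lambda$. Taylor's formula and \eqref{eq:tau} give $R_n(x)=R_n^0+\mathcal L_n(\xi)+O(\tau_ns_n^2)$. The linear form $\mathcal L_n$ vanishes on infinitesimal isometries. By the linear version of the chaining argument, the linearized strains of the bonds in $\Lambda_{n+10}$ determine $\xi$ on $\Lambda_n$ modulo infinitesimal isometries, with a constant $Cn^2$. So $\mathcal L_n$ is a combination of these strains, with coefficients $c_{n,b}$ satisfying $\sum_b|c_{n,b}|\leq\tau_n$. By averaging we make the coefficients invariant under the point group. Linearized and true strains differ by $O(|\xi|^2)$, hence
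\[
R_n(x)=R_n^0+\sum_bc_{n,b}\,\delta_{\iota b}+O(\tau_ns_n(x)^2).
\]
Dilations show that $\sum_bc_{n,b}=R_n'$.

The bonds of $\Lambda$ form six translation classes, which the point group permutes transitively. The coefficients in each class therefore sum to $R_n'/6$. Now sum over the $n$-perfect points $x$. A bond of $X$ receives the total coefficient $R_n'/6$ if all points within $20n$ of it are $n$-perfect. By \eqref{eq:count} there are at most $Cn^{10}\cD$ other bonds. Thus
\[
\sum_{x\ n\text{-perfect}}R_n(x)=NR_n^0+\frac{R_n'}6\sum_b\delta_b+O(\tau_n\cD).
\]
Insert this in \eqref{eq:telescope} and use $\sum R_n^0=R_0$ and $\sum R_n'=R_0'$.
\end{proof}

We state the conclusion in the original units, in which $V(r)=e^{-r}/r$.

\begin{theorem}[Crystallization of Yukawa particles]\label{thm:particles}
Given $C_1$, $\theta$, and a sufficiently large $d_0$, there is a $\mu_0>0$ with the following property. For $0<\mu<\mu_0$ and every weak many-body term with constants $C_1,\theta$, there is an $\ell=\log(2/\mu)+o(1)$ such that, among all tori $\T$ and all $d_0$-separated periodic sets $X$, the quantity $H(X)/|\T|$ is minimized exactly by the congruent copies of $\ell\Lambda$. If $R=0$, no separation needs to be assumed.
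\end{theorem}
\begin{proof}
By Section~\ref{sec:norm}, a set which is not $d_1$-separated has strictly larger energy than one which is. For $R=0$ this argument works for every minimal distance. For $d_1$-separated sets, Lemmas~\ref{lem:short} and~\ref{lem:long} and \eqref{eq:balance} give, in the rescaled units,
\begin{equation}\label{eq:final}
H(X)+p|\T|\geq\big(ce^{-0.66\ell}-Ce^{-0.67\ell}\big)\cD\geq\frac c2e^{-0.66\ell}\cD .
\end{equation}
The left hand side vanishes for $\Lambda$. If it vanishes for $X$, then all points are cubic and all strains are zero. By \eqref{eq:rigid} and chaining, $X$ is a copy of $\Lambda$.
\end{proof}

\section{Minimizers of the Ohta-Kawasaki functional}\label{sec:main}

We return to the units of \eqref{eq:F}.

\begin{theorem}[Fcc minimizers]\label{thm:main}
There is an $\e_0>0$ such that for each $\e\in(0,\e_0)$ there is an $m_1>m_c$ for which the following holds. If $0\leq m\leq m_c$, the constant $m$ minimizes $\cF$ on every torus. If $m_c<m<m_1$, there are a length $\ell$ and a function $U$ of mean $m$, with period lattice $\ell\Lambda$, such that for every flat three-dimensional torus $\T$ and every $u\in H^1(\T)$ of mean $m$
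\begin{equation}\label{eq:main}
\frac{\cF(u;\T)}{|\T|}\geq\frac{\cF(U;\R^3/\ell\Lambda)}{v_0\ell^3}.
\end{equation}
Equality holds if and only if $u$, as a function on $\R^3$, is $U$ composed with an isometry. As $m\downarrow m_c$,
\[
\ell=\frac1\kappa\log\frac1{m-m_c}+O(1),\qquad\Big\|U-m-\sum_{x\in\ell\Lambda}Q(\cdot-x)\Big\|_\infty\to0,
\]
where $Q$ is the radial droplet of Theorem~\ref{thm:droplet}. Finally $m_c/\e\to e_*/2$ as $\e\to0$.
\end{theorem}
\begin{proof}
The claim for $m\leq m_c$ was noted in Section~\ref{sec:setup}, and the last claim follows from Lemmas~\ref{lem:balls} and~\ref{lem:single}. Apply Theorem~\ref{thm:particles} to the many-body term of Lemma~\ref{lem:reduction}, whose constants are uniform in $m$. By Lemma~\ref{lem:tail}, $0<\mu<\mu_0$ if $m-m_c>0$ is small. Let $U:=m+w_{\ell\Lambda}$. The asymptotic statements follow from \eqref{eq:ell} and Lemma~\ref{lem:reduction}.

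Given $u$, lift it to a cover of $\T$ of large size. Every minimizer on the cover is of the form $m+w_X$, by Lemma~\ref{lem:reduction}. By Theorem~\ref{thm:particles} its energy per volume is at least that of $U$. This proves \eqref{eq:main}. If equality holds, the lift of $u$ is itself a minimizer. Then $u=m+w_X$ with $X$ congruent to $\ell\Lambda$.
\end{proof}

In particular, on each cubic torus of side $k\sqrt2\,\ell$, $k\in\mathbb N$, the minimizers are exactly the copies of $U$ that fit on it. This has a consequence for the diffuse interface graph functional $F_\e$ of \cite[Section 4.1]{vG}.

\begin{corol}\label{cor:graph}
Let $\e<\e_0$ and $m_c<m<m_1$. Consider the nearest neighbour grid graph of mesh size $h$ on one of these cubic tori, with edge weights $\e h^{-2}$, and take $r=0$ and $\gamma=\e$ in $F_\e$. As $h\to0$, the piecewise constant extensions of minimizers of $F_\e$ with mean $m$ are precompact in $L^2$, and every limit is a congruent copy of $U$.
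\end{corol}
\begin{proof}
With these choices $h^3F_\e$ is the usual finite difference version of $\cF$. Sampling $U$ and correcting the mean shows that the minimal values have upper limit at most $\cF(U)$. The discrete Rellich theorem gives compactness. The local terms are lower semicontinuous, and the $H^{-1}$ term converges, as its Fourier series shows. So every limit minimizes $\cF$.
\end{proof}

\section{Discussion and future work}\label{sec:future}

We have shown that the Ohta-Kawasaki functional with a thin interface leaves the disordered state by forming an exact fcc crystal, whose period diverges logarithmically at the transition. The choice of fcc among the close packings is made by pairs at distance $\sqrt{8/3}\,\ell$, and estimate \eqref{eq:final} also bounds the number of defects in terms of the excess energy.

Our constants come from compactness arguments, so the interval $(m_c,m_1)$ is not explicit. The proof needs droplets that are many screening lengths apart. At larger masses, and in the sharp interface model, where screening is absent, the body-centred cubic lattice is expected instead. That conjecture remains open, as does the optimality of cylinders. On a graph with fixed mesh size the period $\ell$ competes with the grid, and it would be interesting to know whether minimizers then lock into commensurate lattices.

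\appendix

\section{The optimal liquid drop}\label{app:drop}

The idea of testing the Euler-Lagrange equation with the capacitary measure is taken from \cite{CG}.

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
The infimum $e$ of $(\sigma P(\Omega)+D(\chi_\Omega))/|\Omega|$ is attained \cite{FL}. A minimizer $\Omega$ is bounded and connected, and its boundary is of class $C^3$ \cite{KM}. The ball $B_*$ shows that $e\leq e_*$. Dilations give $\sigma P(\Omega)=\frac23e|\Omega|$. Put $y:=|\Omega|/(4\pi\sigma)$, which equals $5/2$ for $B_*$. If $y\leq5/2$, the isoperimetric inequality gives $e=\frac32\sigma P(\Omega)/|\Omega|\geq e_*$, with equality only for translates of $B_*$. It remains to exclude $y>5/2$.

On $\partial\Omega$ we have $\sigma\mathsf H+\varphi=e$, where $\mathsf H$ is the sum of the principal curvatures and $\varphi$ is the potential of $\Omega$. Let $\Sigma$ be the outer boundary of $\Omega$, which is connected. Let $v$ be harmonic outside $\Sigma$, with $v=1$ on $\Sigma$ and $v\to0$ at infinity. The inequalities of Agostiniani and Mazzieri \cite{AM} and of Miao \cite{Miao} state, respectively, that
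\[
4\pi x^2:=\int_\Sigma|\nabla v|^2\geq4\pi,\qquad4\pi+\int_\Sigma\mathsf H|\nabla v|\geq3\int_\Sigma|\nabla v|^2 .
\]
They pass from smooth to $C^3$ surfaces by approximation. The measure $|\nabla v|$ on $\Sigma$ has potential $1$ on $\Omega$, so $\int_\Sigma\varphi|\nabla v|=|\Omega|$. Integrate the Euler-Lagrange equation against it and use the Cauchy-Schwarz inequality:
\[
ex\sqrt{4\pi P(\Omega)}\geq4\pi\sigma(y+3x^2-1),\qquad\text{that is,}\qquad e^3\geq\frac{3\sigma^2}{2y}\Big(\frac{y-1}x+3x\Big)^2 .
\]
Minimizing over $x\geq1$ gives $e^3\geq\frac32\sigma^2(y+2)^2/y$ for $y\leq4$, and $e^3\geq18\sigma^2(y-1)/y$ for $y\geq4$. For $y>5/2$ the relevant bound exceeds $\frac{243}{20}\sigma^2=e_*^3$, a contradiction.
\end{proof}

\section{The local Kepler inequality}\label{app:kepler}

We use the computer-assisted proof in \cite{H05,HF}, as revised in \cite{Rev}. In its normalization $Y$ is saturated and $2$-separated. We need the following items from \cite[Sections 1--5]{H05}.

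\begin{itemize}
\item[(H1)] The \emph{$Q$-system} is a family of nonoverlapping simplices with vertices in $Y$. Each has five edges of length at most $2.51$ and a sixth of length below $\sqrt8$. If the sixth edge exceeds $2.51$, the simplex is a \emph{quarter}, and all quarters along that edge belong to the system. The choices involved can be made periodically. A \emph{barrier} is a face of one of these simplices or a triangle with edges at most $2.51$. The \emph{$V$-cells} $VC(x)$ partition space up to a null set. A point is assigned to the nearest $x\in Y$ among those that lie in the cube of side $4$ centred at it and are not hidden from it by a barrier.

\item[(H2)] Each vertex $x$ of a simplex $S$ in the system carries a uniformly bounded number
\[
A_1(S,x)=\frac{\mathrm{vor}(S,x)-\mathrm{score}(S,x)}{4\delta_{\rm oct}},\qquad\mathrm{vor}(S,x):=4\Big(\frac{\mathrm{sol}(S,x)}3-\delta_{\rm oct}\mathrm{vol}(S,x)\Big),
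\]
and these four numbers sum to zero. Here $\mathrm{sol}$ is the solid angle, $\mathrm{vol}$ is the analytic continuation of the volume of the part of $S$ nearest to $x$, and $\delta_{\rm oct}$ is the packing density in the regular octahedron. If $S$ is not a quarter, or is one of the four quarters of an octahedron, its scores are convex combinations of the four numbers $\mathrm{vor}(S,\cdot)$.

\item[(H3)] Let $A(x):=|VC(x)|-|\Vor(x)|+\sum_{S\ni x}A_1(S,x)$. Then $|\Vor(x)|+A(x)$ is a continuous function on the compact space of decomposition stars, whose coordinates include the positions of the points near $x$. Its minimum is $\sqrt{32}$. At a minimum the points within $2.51$ of $x$ form the fcc or hcp kissing arrangement \cite[Theorems 1.5--1.7]{H05}.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:kepler}]
In this normalization put
\[
a(x,y):=|VC(x)\cap\Vor(y)|-|VC(y)\cap\Vor(x)|+\frac14\sum_{S\ni x,y}\big(A_1(S,x)-A_1(S,y)\big).
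\]
This function is bounded and antisymmetric, vanishes for $|x-y|>2+2\sqrt3$, and satisfies $\sum_ya(x,y)=A(x)$. Part 1 is then (H3).

If part 2 failed, a local limit of counterexamples would have the fcc or hcp kissing arrangement at every point, by the compactness in (H3). It would be a close packing, a contradiction.

For part 3 we may assume that $s$ is small. The simplices of the $Q$-system at $x$ are then tetrahedral cells or quarters of octahedral cells. For a regular tetrahedron the four values of $\mathrm{vor}$ agree. For a quarter of a regular octahedron they all vanish, by the definition of $\delta_{\rm oct}$. Since $\mathrm{vor}$ is analytic near these simplices, $A_1=O(s)$.

The nearby barriers are faces of cells and triangles spanned by a diagonal and a third vertex of an octahedron. Consider a point in the interior of a cell. Its nearest point of $Y$ is a vertex of that cell, so no face hides it. In the regular octahedron with vertices $\pm\sqrt2e_j$, the points nearest to $\sqrt2e_1$ satisfy $x_1\geq\max(|x_2|,|x_3|)$, while the interior triangles not containing this vertex lie in $\{x_1\leq0\}$. After a perturbation of size $s$, the nearest vertex can therefore be hidden only from points within $Cs$ of the centre. Thus $VC(x)$ and $\Vor(x)$ differ by volume $O(s)$, and $|a(x,y)|\leq Cs$.
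\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AM} V. Agostiniani and L. Mazzieri, \emph{Monotonicity formulas in potential theory}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem{ACO} G. Alberti, R. Choksi, and F. Otto, \emph{Uniform energy distribution for an isoperimetric problem with long-range interactions}, J. Amer. Math. Soc. 22 (2009).
\bibitem{BL} X. Blanc and M. Lewin, \emph{The crystallization conjecture: a review}, EMS Surv. Math. Sci. 2 (2015).
\bibitem{CG} O. Chodosh and M. Gianocca, \emph{No compromise in the liquid drop model}, preprint (2026).
\bibitem{CP} R. Choksi and M. A. Peletier, \emph{Small volume fraction limit of the diblock copolymer problem I, II}, SIAM J. Math. Anal. 42 (2010) and 43 (2011).
\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, and M. Viazovska, \emph{Universal optimality of the $E_8$ and Leech lattices and interpolation formulas}, Ann. of Math. 196 (2022).
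\bibitem{dFM} D. G. de Figueiredo and E. Mitidieri, \emph{A maximum principle for an elliptic system and applications to semilinear problems}, SIAM J. Math. Anal. 17 (1986).
\bibitem{FT} L. Flatley and F. Theil, \emph{Face-centered cubic crystallization of atomistic configurations}, Arch. Ration. Mech. Anal. 218 (2015).
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A compactness lemma and its application to the existence of minimizers for the liquid drop model}, SIAM J. Math. Anal. 47 (2015).
\bibitem{Fug} B. Fuglede, \emph{Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$}, Trans. Amer. Math. Soc. 314 (1989).
\bibitem{vG} Y. van Gennip, \emph{An MBO scheme for minimizing the graph Ohta-Kawasaki functional}, arXiv:1711.04715.
\bibitem{GMS} D. Goldman, C. B. Muratov, and S. Serfaty, \emph{The $\Gamma$-limit of the two-dimensional Ohta-Kawasaki energy I, II}, Arch. Ration. Mech. Anal. 210 (2013) and 212 (2014).
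\bibitem{H05} T. C. Hales, \emph{A proof of the Kepler conjecture}, Ann. of Math. 162 (2005).
\bibitem{DSP} T. C. Hales, \emph{Dense Sphere Packings}, Cambridge University Press, 2012.
\bibitem{HF} T. C. Hales and S. P. Ferguson, \emph{The Kepler conjecture}, special issue, Discrete Comput. Geom. 36 (2006).
\bibitem{Rev} T. C. Hales, J. Harrison, S. McLaughlin, T. Nipkow, S. Obua, and R. Zumkeller, \emph{A revision of the proof of the Kepler conjecture}, Discrete Comput. Geom. 44 (2010).
\bibitem{KM} H. Kn\"upfer and C. B. Muratov, \emph{On an isoperimetric problem with a competing nonlocal term II}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{KMN} H. Kn\"upfer, C. B. Muratov, and M. Novaga, \emph{Emergence of nontrivial minimizers for the three-dimensional Ohta-Kawasaki energy}, Pure Appl. Anal. 2 (2020).
\bibitem{LNW} F.-H. Lin, W.-M. Ni, and J. Wei, \emph{On the number of interior peak solutions for a singularly perturbed Neumann problem}, Comm. Pure Appl. Math. 60 (2007).
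\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{MB} M. W. Matsen and F. S. Bates, \emph{Unifying weak- and strong-segregation block copolymer theories}, Macromolecules 29 (1996).
\bibitem{Miao} P. Miao, \emph{Mass, capacitary functions, and the mass-to-capacity ratio}, Peking Math. J.; arXiv:2207.03467.
\bibitem{Mod} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987).
\bibitem{Mul} S. M\"uller, \emph{Singular perturbations as a selection criterion for periodic minimizing sequences}, Calc. Var. Partial Differential Equations 1 (1993).
\bibitem{Mur} C. B. Muratov, \emph{Droplet phases in non-local Ginzburg-Landau models with Coulomb repulsion in two dimensions}, Comm. Math. Phys. 299 (2010).
\bibitem{OK} T. Ohta and K. Kawasaki, \emph{Equilibrium morphology of block copolymer melts}, Macromolecules 19 (1986).
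\bibitem{OAI} OpenAI, \emph{Universal optimality of the triangular lattice}, preprint (2026), github.com/openai/math.
\bibitem{Reg} D. Reggiani, \emph{Global minimality of lamellae for isotropic Ohta-Kawasaki and Yukawa energies}, arXiv:2610.08485.
\bibitem{RW} X. Ren and J. Wei, \emph{On energy minimizers of the diblock copolymer problem}, Interfaces Free Bound. 5 (2003).
\bibitem{Sem} A. N. Semenov, \emph{Microphase separation in diblock-copolymer melts: ordering of micelles}, Macromolecules 22 (1989).
\bibitem{Th} F. Theil, \emph{A proof of crystallization in two dimensions}, Comm. Math. Phys. 262 (2006).
\bibitem{Ton} Y. Tonegawa, \emph{Phase field model with a variable chemical potential}, Proc. Roy. Soc. Edinburgh Sect. A 132 (2002).

\end{thebibliography}

\end{document}
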